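\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage{enumitem}
\usepackage[margin=28mm,a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\dR}{\mathrm{dR}}
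\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\crys}{\mathrm{crys}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\numberwithin{equation}{section}

\begin{document}

\title{Supersingular and ordinary symplectic varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J42, 14G17, 14F30}
\keywords{Symplectic varieties, hyperk\"ahler varieties, supersingularity, ordinary reduction, Newton polygons}

\begin{abstract}
Let $X$ be a symplectic variety in characteristic $p$ whose second crystalline cohomology is supersingular.
Fu and Li conjectured that $X$ is supersingular in every degree, is unirational, and has a supersingular abelian motive.
We disprove each of these assertions by irreducible symplectic varieties of every even dimension at least four in characteristic $2$.
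We then prove, in every characteristic and for every deformation type, that all Newton polygons of $X$ are supersingular if $X$ has torsion-free crystalline cohomology and degenerate Hodge--de Rham spectral sequence, or if $X$ is a good reduction of a symplectic variety.
For good reductions of hyperk\"ahler varieties we express every Newton polygon through the one in degree two.
We also deduce Serre's ordinary reduction conjecture for hyperk\"ahler varieties.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Hodge decomposition of a complex hyperk\"ahler variety can be recovered from its cohomology ring and the Hodge decomposition in degree two.
In characteristic $p$ one expects the slopes of Frobenius to behave in the same way.
We show that this expectation is false for general symplectic varieties, and true under either of two standard hypotheses.

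Let $k$ be an algebraically closed field of characteristic $p>0$, with ring of Witt vectors $W$, and put $K_0=W[1/p]$.
A \emph{symplectic form} is a closed, nowhere-degenerate $2$-form.
As in \cite[Definition~3.1]{FL}, a \emph{symplectic variety} is a smooth projective variety with trivial \'etale fundamental group which admits such a form; it is \emph{irreducible} if $h^0(\Omega^2)=1$.
An irreducible symplectic variety in characteristic zero is called \emph{hyperk\"ahler}.
For $X$ smooth and proper over $k$ we put
\[
  D^j=D^j(X)=\HH^j_{\crys}(X/W)[1/p],
\]
and we call $D^j$ \emph{supersingular} if its only slope is $j/2$.

\subsection{Supersingular symplectic varieties}

A variety is \emph{$2^{\mathrm{nd}}$-Artin supersingular} if $D^2$ is supersingular, and \emph{fully Artin supersingular} if every $D^j$ is.
It is \emph{fully Shioda supersingular} if its even cohomology is spanned by algebraic classes and its odd cohomology comes, through correspondences, from the first cohomology of supersingular abelian varieties.
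The following is \cite[Conjecture~A]{FL}.

\begin{conjecture}[Fu--Li]\label{conj:FL}
Let $X$ be a $2^{\mathrm{nd}}$-Artin supersingular symplectic variety over $k$. Then:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item $X$ is fully Shioda supersingular, and hence fully Artin supersingular;
\item $X$ is unirational;
\item $X$ is rationally chain connected;
\item the rational Chow motive of $X$ is a direct summand of the motive of a supersingular abelian variety.
\end{enumerate}
\end{conjecture}

The evidence comes from the known deformation types: moduli spaces of sheaves on $K3$ and abelian surfaces \cite{FL}, O'Grady's sixfolds \cite{FLZ}, varieties of $K3^{[n]}$-type \cite{Yang}, and the recent work of Fu--Huang--Li \cite{FHL}.
These arguments relate $X$ to a surface, and so do not apply to an arbitrary deformation type.

\subsection{Slopes in higher degrees}

For a good reduction of an arbitrary hyperk\"ahler variety, Zou showed that $D^2$ determines the slopes in $[0,1)$ in every degree, by combining Verbitsky's theorem with weak admissibility \cite[\S4]{Zou}.
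The slopes which are at least one, and in particular all slopes in odd degrees, are not seen by that comparison.

The same question arises at the other end of the Newton stratification.
A conjecture attributed to Serre predicts that a smooth projective variety over a number field has ordinary reduction, in the sense of Bloch--Kato \cite{BK}, at a set of primes of positive density; see \cite{JR}, and \cite{MS} for a weaker form.
It is known for abelian surfaces \cite{Ogus} and $K3$ surfaces \cite{JR,BZ}, with finer density results in \cite{CL}.
The proofs bound the trace of Frobenius on $\HH^2$, and such bounds give no control in higher degrees.

\subsection{Main results}

We begin with the negative result.

\begin{introtheorem}\label{thm:A}
Let $p=2$ and $n\ge2$.
There is an irreducible symplectic variety $X$ of dimension $2n$ over $k$ such that $\rho(X)=b_2(X)$ and $D^{2n}(X)$ has a nonzero part of slope zero.
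It is $2^{\mathrm{nd}}$-Artin supersingular, but it is neither fully Artin supersingular nor uniruled.
All four assertions of Conjecture~\ref{conj:FL} fail for $X$.
\end{introtheorem}

The variety $X$ is the universal cover of the Hilbert scheme of $n$ points on an Enriques surface whose canonical double cover is \'etale.
Over $\CC$ this construction gives the Calabi--Yau manifolds of Oguiso--Schr\"oer \cite{OS}.
In characteristic $2$ the Enriques surface has trivial canonical bundle, and the same construction becomes symplectic.
Hilbert schemes of a different kind of Enriques surface, the supersingular ones, were used by Srivastava \cite{Sri} to exhibit other pathologies.

Our positive results concern smooth proper varieties $X/k$ of dimension $2n$ of one of the following two types.
Neither requires simple connectedness.
\begin{enumerate}[leftmargin=3.4em]
\item[(MO)] $X$ is projective, admits a symplectic form, and is \emph{Mazur--Ogus}: its crystalline cohomology is torsion-free and its Hodge--de Rham spectral sequence degenerates at $E_1$.
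\item[(GR)] $X$ is a good reduction of a smooth projective variety $Y$ in characteristic zero which admits a symplectic form.
\end{enumerate}
In type (GR) the ramification is arbitrary, the cohomology of $X$ may have torsion, and $X$ itself need not carry a symplectic form.

\begin{introtheorem}\label{thm:B}
Let $X$ be of type \textup{(MO)} or \textup{(GR)}, in any characteristic $p>0$.
If $X$ is $2^{\mathrm{nd}}$-Artin supersingular, then $X$ is fully Artin supersingular.
\end{introtheorem}

This is the assertion of Conjecture~\ref{conj:FL} about slopes, and Theorem~\ref{thm:A} shows that some hypothesis is needed for it.
We do not address algebraic cycles or unirationality for these two types, and we have no counterexample in odd characteristic.

The main step is an inequality: a subisocrystal of $\bigoplus_jD^j$ which is stable under multiplication by $D^2$ has mean slope at least $n$ (Theorem~\ref{thm:inequality}).
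It comes from the Lefschetz property of the symplectic form on a formal lift, and weak admissibility transfers it from the Hodge filtration to Frobenius.
On a direct summand, the Lefschetz property of an ample class shows that the mean degree is $2n$.
When $D^2$ is supersingular, these two averages force every slope in degree $j$ to be $j/2$.

Write $h^{a,b}$ for the Hodge numbers of $X$ in type (MO), and for those of $Y$ in type (GR).
We call $D^j$ \emph{ordinary} if its slopes are the integers $a$, with multiplicities $h^{a,j-a}$.

\begin{introtheorem}\label{thm:C}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item Let $X$ be of type \textup{(GR)}, or of type \textup{(MO)} with $p>n$.
If $D^2$ is ordinary, then every $D^j$ is ordinary.
\item Let $X$ be a good reduction of a hyperk\"ahler variety $Y$, and suppose that $D^2$ is not supersingular.
Its smallest slope is then $1-\frac1h$ for an integer $1\le h<b_2/2$, and the slopes of $D^j$ are the numbers
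\[
  \frac j2+\frac{\mu_1+\dots+\mu_h}{h},
\]
where $\mu$ runs, with multiplicity, through the weights of the Looijenga--Lunts--Verbitsky representation of $\so(b_2)$ on $\HH^j(Y)$.
\end{enumerate}
\end{introtheorem}

Part (i) compares the variance of the slopes with the variance of the Hodge weights.
For part (ii) we show that the slope grading lies in the Looijenga--Lunts--Verbitsky algebra.
The first part has the following arithmetic consequence.

\begin{introtheorem}\label{thm:D}
Let $Y$ be a smooth projective variety over a number field $F$.
Suppose that $Y_{\overline F}$ is hyperk\"ahler, or more generally has a finite \'etale cover by a product of hyperk\"ahler varieties, abelian surfaces and elliptic curves.
Then there is a finite extension $F'/F$ such that $Y_{F'}$ has good Bloch--Kato ordinary reduction at a set of primes of density one.
\end{introtheorem}

The Mumford--Tate conjecture for hyperk\"ahler varieties was recently proved in all degrees by Ito--Zou \cite{IZ}, after work of Tang--Zou \cite{TZ}.
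Over number fields it offers another route to Theorem~\ref{thm:C}(ii), and thus to Theorem~\ref{thm:D}.
Our proofs do not use it.
This matters for type (MO), where the lift that we work with need not be algebraic.

Section~\ref{sec:prelim} contains the linear algebra, and Section~\ref{sec:inequality} proves the slope inequality.
Theorems~\ref{thm:B} and~\ref{thm:C} are proved in Section~\ref{sec:newton}, and Theorem~\ref{thm:D} in Section~\ref{sec:serre}.
Section~\ref{sec:enriques} constructs the varieties of Theorem~\ref{thm:A}.

\subsection{Conventions}

Varieties are geometrically integral.
The letter $K$ denotes a finite extension of $K_0$.
A \emph{good reduction} of a smooth projective $K$-variety $Y$ is the special fibre of a smooth proper $\Oh_K$-scheme with generic fibre $Y$.
We write $D=\bigoplus_jD^j$ for the cohomology ring and $\varphi$ for its Frobenius, with the normalisation in which divisor classes have slope one.
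The part of slope $\lambda$ of an isocrystal $M$ is $M_\lambda$, and $M_K=M\otimes_{K_0}K$.
Weights of $\so(b)$ are written $\mu=(\mu_1,\dots,\mu_{\lfloor b/2\rfloor})$, in the coordinates where the nonzero weights of the standard representation are the unit vectors and their negatives.

\section{Preliminaries on slopes and Lefschetz operators}
\label{sec:prelim}

This section fixes the facts about crystalline cohomology that we need and proves two lemmas on nilpotent operators.

\subsection{Slopes and Hodge weights}

For an isocrystal $M$ with a decreasing filtration on $M_K$, put
\[
  t_N(M)=\sum_\lambda\lambda\dim M_\lambda,\qquad
  t_H(M)=\sum_aa\dim\gr^aM_K .
\]
Recall that $M$ is \emph{weakly admissible} if $t_H(M')\le t_N(M')$ for all subisocrystals $M'$ with the induced filtration, with equality for $M'=M$.
Its Newton polygon then lies on or above its Hodge polygon and has the same endpoints.

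\begin{theorem}\label{thm:comparison}
Let $\fX$ be a smooth proper formal scheme over $\Oh_K$, with special fibre $X$ and rigid generic fibre $Y$.
There is an isomorphism of graded rings $D(X)_K\simeq\HH^\bullet_{\dR}(Y/K)$.
The Hodge filtration has graded pieces $\gr^aD^j_K=\HH^{j-a}(Y,\Omega^a_Y)$ and makes $D^j$ the filtered isocrystal of the crystalline representation $\HH^j_{\et}(Y_{\overline K},\QQ_p)$.
In particular $D$ is weakly admissible.
\end{theorem}

\begin{proof}
The ring isomorphism is due to Berthelot--Ogus \cite[\S2]{BO83}, the degeneration of the Hodge--de Rham spectral sequence to Scholze \cite[Corollary~1.8]{Scholze}, and the crystalline comparison is \cite[Theorem~1.1(i)]{BMS}.
\end{proof}

\begin{lemma}\label{lem:HL}
Let $X$ be a smooth projective variety over $k$, or a good reduction, of dimension $d$.
There is a class $\omega\in D^2$ with $\varphi(\omega)=p\omega$ such that $\omega^i\colon D^{d-i}\to D^{d+i}$ is bijective for all $i\ge0$.
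The slopes of $D^j$ are symmetric under $\lambda\mapsto j-\lambda$.
\end{lemma}

\begin{proof}
For projective $X$ take an ample class.
The assertion is the crystalline hard Lefschetz theorem, proved over finite fields in \cite{KM} and extended to $k$ by spreading out.
For a good reduction, extend an ample line bundle on $Y$ to the regular model, and use hard Lefschetz on $Y$ together with the compatibility of Chern classes \cite[\S3]{BO83}.
The symmetry follows from hard Lefschetz and Poincar\'e duality.
\end{proof}

\begin{lemma}\label{lem:convex}
Let $M$ be weakly admissible and let $f\colon\mathbb R\to\mathbb R$ be strictly convex. Then
\[
  \sum_\lambda f(\lambda)\dim M_\lambda\le\sum_af(a)\dim\gr^aM_K,
\]
with equality if and only if the Newton and Hodge polygons of $M$ coincide.
\end{lemma}

\begin{proof}
The relative position of the two polygons says that the Hodge weights majorise the slopes.
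Now apply Karamata's inequality.
\end{proof}

\subsection{Lefschetz operators}

Let $V=\bigoplus_{a\in\QQ}V_a$ be a finite-dimensional graded vector space and $e$ an operator of degree $2$.

\begin{definition}
The operator $e$ is \emph{Lefschetz with centre $m\in\ZZ$} if the grading is integral and $e^i\colon V_{m-i}\to V_{m+i}$ is bijective for every $i\ge0$.
\end{definition}

For any nilpotent operator $e$, graded or not, we put
\[
  v(e)=\sum_{i\ge1}2i\,\rank(e^i).
\]

\begin{lemma}\label{lem:linear}
\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.2em]
\item Let $e$ be Lefschetz with centre $m$, and let $V'\subseteq V$ be a graded $e$-stable subspace.
Then $\sum_aa\dim V'_a\ge m\dim V'$.
Equality holds if $V'$ has a graded $e$-stable complement.
\item For every $e$ of degree $2$ and every $m$ we have $\sum_a(a-m)^2\dim V_a\ge v(e)$.
Equality holds if $e$ is Lefschetz with centre $m$.
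\item The number $v(e)$ does not increase when $e$ is replaced by its reduction modulo $p$ on a stable $W$-lattice, or by the induced operator on the associated graded space of a finite filtration with $e\Fil^a\subseteq\Fil^{a+s}$ for a fixed $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Injectivity of $e^i$ gives $\dim V'_{m+i}\ge\dim V'_{m-i}$ for $i\ge0$, which implies the inequality.
It is an equality for $V$, and hence for both summands of a stable decomposition.

(2) Choose a homogeneous Jordan basis.
A block of size $r$ contributes $\sum_{i=1}^{r-1}2i(r-i)=(r^3-r)/3$ to $v(e)$.
Its degrees are $c-r+1,c-r+3,\dots,c+r-1$ for some $c\in\QQ$, so it contributes $(r^3-r)/3+r(c-m)^2$ to the left-hand side.
For a Lefschetz operator the primitive decomposition gives $c=m$ for every block.

(3) Neither operation increases the rank of $e^i$.
\end{proof}

In characteristic zero the next lemma goes back to Fujiki \cite{Fujiki}.

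\begin{lemma}\label{lem:symplectic}
Let $Z$ be a smooth proper variety or rigid space of dimension $2n$ over a field of characteristic $0$ or $p>n$, with a nowhere-degenerate $2$-form $\sigma$.
Put $V=\bigoplus_{a,b}\HH^b(Z,\Omega^a_Z)$.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.2em]
\item Multiplication by $\sigma$ is Lefschetz with centre $n$ for the grading of $V$ by $a$.
\item If $Z$ is a projective variety in characteristic zero, there is $\eta\in\HH^2(Z,\Oh_Z)$ such that multiplication by $\eta$ is Lefschetz with centre $n$ for the grading by $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to show that $\sigma^i\colon\Omega^{n-i}_Z\to\Omega^{n+i}_Z$ is bijective on each fibre.
Write $\sigma=\sum_r e_r\wedge f_r$ in a symplectic basis.
The exterior algebra is the tensor product of the spaces $\langle1,e_r\wedge f_r\rangle\oplus\langle e_r\rangle\oplus\langle f_r\rangle$.
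It is therefore a sum of tensor powers, of exponent at most $n$, of the standard representation of $\mathrm{SL}_2$.
Here $\sigma$ acts as the raising operator, and forms of degree $a$ have weight $a-n$.
By the assumption on the characteristic, these tensor powers are sums of the simple modules $\mathrm{Sym}^r$ with $r\le n$.
On each of these the $i$-th power of the raising operator maps weight $-i$ bijectively to weight $i$.

(2) The condition on $\eta$ is Zariski open in $\HH^2(Z,\Oh_Z)$, and the ground field is infinite.
It is thus enough to find such a class after descending $(Z,\sigma)$ to a finitely generated field and extending scalars to $\CC$.
There we take $\eta=\overline\sigma$ and conjugate (1).
\end{proof}

\section{Symplectic lifts and the slope inequality}
\label{sec:inequality}

In this section $X$ has dimension $2n$ and is of type (MO) or (GR).
We first place the two types on the same footing.

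\subsection{Formal lifts}

\begin{proposition}\label{prop:lift}
The variety $X$ is the special fibre of a smooth proper formal scheme $\fX$ over some $\Oh_K$ whose generic fibre carries a symplectic form and has Hodge numbers $h^{a,b}$.
\end{proposition}

\begin{proof}
In type (GR), complete the given model along its special fibre.

In type (MO), the Pfaffian of the symplectic form trivialises the canonical bundle.
By a theorem of Brantner--Taelman \cite[Corollary~7.19]{BT}, a smooth proper Mazur--Ogus variety with trivial canonical bundle has unobstructed deformations in mixed characteristic.
So $X$ lifts to a smooth proper formal scheme $\fX$ over $W$.
Let $r^{a,b}$ be the rank of $\HH^b(\fX,\Omega^a_{\fX/W})$.
The Hodge--de Rham spectral sequence of $\fX$, semicontinuity, and the Mazur--Ogus hypothesis give
\[
  \dim D^j\le\sum_{a+b=j}r^{a,b}\le\sum_{a+b=j}h^{a,b}(X)=\dim D^j .
\]
Hence $r^{a,b}=h^{a,b}(X)$, and the universal coefficient sequence shows that all the groups $\HH^b(\fX,\Omega^a_{\fX/W})$ are torsion-free.
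In particular the symplectic form of $X$ lifts to $\fX$.
The lift is nowhere degenerate by Nakayama's lemma, and it is closed on the generic fibre by the degeneration in Theorem~\ref{thm:comparison}.
\end{proof}

We fix such a lift, with generic fibre $Y$ and symplectic form $\sigma$, and give $D_K$ the resulting Hodge filtration.

\subsection{The inequality}

\begin{theorem}\label{thm:inequality}
Let $M\subseteq D$ be a subisocrystal with $D^2\cdot M\subseteq M$. Then
\[
  t_N(M)\ge n\dim M .
\]
\end{theorem}

\begin{proof}
The class of $\sigma$ lies in $\Fil^2D^2_K$.
Multiplication by it preserves $M_K$ and maps $\Fil^aD_K$ into $\Fil^{a+2}D_K$.
Hence
\[
  \gr M_K\subseteq\gr D_K=\bigoplus_{a,b}\HH^b(Y,\Omega^a_Y)
\]
is a $\sigma$-stable subspace, graded by $a$.
Lemmas~\ref{lem:symplectic}(1) and~\ref{lem:linear}(1) give $t_H(M)\ge n\dim M$, and $t_N(M)\ge t_H(M)$ by Theorem~\ref{thm:comparison}.
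\end{proof}

Let $\nu\in\End_{K_0}(D)$ be the operator which acts on $D^j_\lambda$ as multiplication by $\lambda-j/2$.
Slopes and degrees add under cup product, so $\nu$ is a derivation.
It commutes with $\varphi$, and it vanishes on $D^j$ exactly when $D^j$ is supersingular.

\begin{corollary}\label{cor:trace}
Let $D=\bigoplus_cM_c$ be a decomposition into graded subisocrystals, each stable under multiplication by $D^2$.
Then $\tr(\nu\mid M_c)=0$ for every $c$.
\end{corollary}

\begin{proof}
The class $\omega$ of Lemma~\ref{lem:HL} is Lefschetz with centre $2n$ for the cohomological degree, and it preserves the decomposition.
So $\sum_jj\dim M_c^j=2n\dim M_c$ by Lemma~\ref{lem:linear}(1), and Theorem~\ref{thm:inequality} gives
\[
  \tr(\nu\mid M_c)=t_N(M_c)-n\dim M_c\ge0 .
\]
The sum of these traces is $\tr(\nu\mid D)$, which vanishes by the symmetry of slopes.
\end{proof}

\section{Newton polygons in all degrees}
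\label{sec:newton}

We keep the notation of Section~\ref{sec:inequality} and treat the supersingular, ordinary and intermediate cases in turn.

\subsection{The supersingular case}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The derivation $\nu$ vanishes on $D^2$, so it commutes with multiplication by $D^2$.
Its eigenspaces $M_c=\bigoplus_jD^j_{j/2+c}$ therefore satisfy the hypotheses of Corollary~\ref{cor:trace}.
We obtain $c\dim M_c=0$ for every $c$, that is, $\nu=0$.
\end{proof}

\subsection{The ordinary case}

\begin{proof}[Proof of Theorem~\ref{thm:C}\textup{(i)}]
Suppose first that $X$ is of type (GR).
The slope-zero part $D^2_0$ has dimension $h^{0,2}$.
Weak admissibility gives $t_H(D^2_0)\le0$, so $(D^2_0)_K\cap\Fil^1=0$, and $(D^2_0)_K$ maps isomorphically onto $\HH^2(Y,\Oh_Y)$.
Let $e\in(D^2_0)_K$ lift the class $\eta$ of Lemma~\ref{lem:symplectic}(2).

Give $(D^j_\lambda)_K$ the degree $j-\lambda$.
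Multiplication by $e$ has degree $2$ for this grading of $D_K$.
It also preserves the Hodge filtration and induces multiplication by $\eta$ on $\gr D_K$.
By Lemma~\ref{lem:linear}(2) and (3),
\[
  \sum_{j,\lambda}(j-\lambda-n)^2\dim D^j_\lambda\ \ge\ v(e)\ \ge\ v(\eta)
  =\sum_{j,a}(j-a-n)^2\,h^{a,j-a}.
\]
For each $j$, Lemma~\ref{lem:convex} with $f(x)=(j-x-n)^2$ gives the opposite inequality between the terms of index $j$.
So equality holds for each $j$, and each $D^j$ is ordinary.

Now let $X$ be of type (MO) with $p>n$, and put $H^j=\HH^j_{\crys}(X/W)$.
By Mazur's theorem \cite[Theorem~8.26]{BO78}, the image of $\{x\in H^j:\varphi(x)\in p^aH^j\}$ in $H^j/p=\HH^j_{\dR}(X)$ is $\Fil^a\HH^j_{\dR}(X)$.
In particular the Hodge polygon of the $F$-crystal $H^2$ equals its Newton polygon.
The Hodge--Newton decomposition \cite[Theorem~1.6.1]{Katz} then gives $H^2=H_0\oplus H_1\oplus H_2$, with $p^{-a}\varphi$ bijective on $H_a$, and $H_2/p=\Fil^2\HH^2_{\dR}(X)$.

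Choose $e\in H_2$ reducing to the class of the symplectic form $\sigma_X$ of $X$.
Multiplication by $e$ has degree $2$ for the grading of $D$ by slope.
Reducing modulo $p$ and passing to the Hodge graded pieces turns it into multiplication by $\sigma_X$.
Lemmas~\ref{lem:linear} and~\ref{lem:symplectic}(1) give
\[
  \sum_{j,\lambda}(\lambda-n)^2\dim D^j_\lambda\ \ge\ v(e)\ \ge\ v(\sigma_X)
  =\sum_{j,a}(a-n)^2\,h^{a,j-a},
\]
and we conclude by Lemma~\ref{lem:convex} as before.
\end{proof}

\subsection{Reductions of hyperk\"ahler varieties}

The possible slopes in degree two are the same as for $K3$ surfaces.
This is \cite[Proposition~4.2]{Zou}; we repeat the argument because our residue field and our varieties are slightly more general.

\begin{lemma}\label{lem:degree-two}
Let $X$ be a good reduction of a variety $Y$ with $h^{0,2}(Y)=1$.
Either $D^2$ is supersingular, or its slopes are $1-\frac1h,\,1,\,1+\frac1h$ with multiplicities $h,\,b_2-2h,\,h$, where $1\le h<b_2/2$.
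\end{lemma}

\begin{proof}
Let $M\subseteq D^2$ be the part of slope less than one.
Since $\dim\gr^0M_K\le1$, we have $t_N(M)\ge t_H(M)\ge\dim M-1$.
A simple summand of $M$ of slope $a/h$, in lowest terms, has dimension $h$ and contributes $h-a\ge1$ to $\dim M-t_N(M)$.
So $M$ is zero or simple of slope $1-\frac1h$.
Lemma~\ref{lem:HL} gives the remaining slopes and shows that the slope one occurs.
\end{proof}

Assume now that $Y$ is hyperk\"ahler.
For $x\in D^2$ let $L_x$ denote multiplication by $x$, and let $\Lambda_x$ be the dual Lefschetz operator whenever $x$ satisfies hard Lefschetz.
Let $\fg\subseteq\End_{K_0}(D)$ be the Lie algebra generated by these operators, $\fg_0$ its part of degree zero, and $\overline\fg=[\fg_0,\fg_0]$.

We use the following theorem of Looijenga--Lunts \cite[Proposition~4.5]{LL} and Verbitsky \cite{Ver}: $\overline\fg$ acts on $D$ by derivations, and restriction to $D^2$ identifies $\overline\fg$ with $\so(D^2,q)$.
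Here $q$ is the Beauville--Bogomolov form, determined up to a scalar by the Fujiki relation that $x^{2n}$ is a fixed nonzero multiple of $q(x)^n$.
The theorem is stated for singular cohomology.
It applies to $D$ because the two graded rings become isomorphic over a common extension field, and the formation of $\fg$ commutes with extension of scalars.

\begin{theorem}\label{thm:LLV}
If $X$ is a good reduction of a hyperk\"ahler variety, then $\nu\in\overline\fg$.
\end{theorem}

The proof splits $\nu$ into an element of $\overline\fg$ and an operator commuting with $\fg$, in the manner of the defect group of Floccari--Fu--Zhang \cite{FFZ}.

\begin{proof}
The derivation $\nu$ vanishes on $D^{4n}$, so $x^{2n-1}\nu(x)=0$ for all $x\in D^2$.
By the Fujiki relation, $\nu|_{D^2}\in\so(D^2,q)$.
Let $\xi\in\overline\fg$ be the element with $\xi|_{D^2}=\nu|_{D^2}$.
The weights of a representation of $\so(b_2)$ have coordinates in $\frac12\ZZ$, so $\xi$ is diagonalisable on $D$ with rational eigenvalues.

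Since $\varphi$ is a semilinear automorphism of the graded ring $D$, it normalises $\overline\fg$.
The elements $\varphi\xi\varphi^{-1}$ and $\xi$ of $\overline\fg$ agree on $D^2$, so they are equal.
Thus $\xi$ preserves each $D^j_\lambda$ and commutes with $\nu$.

It follows that $\delta=\nu-\xi$ is a diagonalisable derivation of degree zero, with rational eigenvalues, which commutes with $\varphi$ and kills $D^2$.
It commutes with every $L_x$.
It then commutes with every $\Lambda_x$, because $[\delta,\Lambda_x]$ has weight $-2$ for the corresponding $\mathfrak{sl}_2$ and is killed by $\operatorname{ad}L_x$.
So the eigenspaces $M_c$ of $\delta$ are graded subisocrystals and $\fg$-submodules.
As $\xi$ is a sum of commutators in $\fg$, its trace on $M_c$ is zero.
Corollary~\ref{cor:trace} now gives
\[
  c\dim M_c=\tr(\nu\mid M_c)-\tr(\xi\mid M_c)=0
\]
for every $c$. Hence $\delta=0$.
\end{proof}

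\begin{proof}[Proof of Theorem~\ref{thm:C}\textup{(ii)}]
By Lemma~\ref{lem:degree-two}, the eigenvalues of $\nu$ on $D^2$ are $\pm\frac1h$, each with multiplicity $h$, and $0$ with positive multiplicity.
Over an algebraic closure, $\nu\in\overline\fg$ is therefore conjugate under $\mathrm{SO}(b_2)$ to the element $\frac1h(1,\dots,1,0,\dots,0)$ of the standard Cartan subalgebra with $h$ nonzero entries.
Its eigenvalues on $D^j$ are the numbers $(\mu_1+\dots+\mu_h)/h$.
\end{proof}

\begin{example}
Let $Y$ be of generalised Kummer type and of dimension at least four.
Then $b_2=7$, and $\HH^3(Y)$ is the spin representation, with weights $(\pm\frac12,\pm\frac12,\pm\frac12)$.
Writing multiplicities in square brackets, the slopes of $D^3$ are
\[
  1^{[4]},\,2^{[4]}\quad(h=1),\qquad
  1^{[2]},\,\tfrac32^{[4]},\,2^{[2]}\quad(h=2),\qquad
  1,\,\tfrac43^{[3]},\,\tfrac53^{[3]},\,2\quad(h=3).
\]
\end{example}

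\section{Ordinary reduction over number fields}
\label{sec:serre}

For a variety $Y$ over a number field and a prime $v$ of good reduction, we write $D^j_v$ for the isocrystal of the geometric special fibre at $v$.
The argument in degree two is the classical one \cite{Ogus,JR,BZ}.

\begin{proposition}\label{prop:density}
Let $Y$ be a smooth projective variety over a number field $F$ with $h^{0,2}(Y)=1$.
After a finite extension of $F$, and after every further finite extension, $D^2_v$ is ordinary for a set of primes $v$ of density one.
\end{proposition}

\begin{proof}
Put $b=b_2(Y)$, choose a prime $\ell>2b$, and let $V=\HH^2_{\et}(Y_{\overline F},\QQ_\ell(1))$.
Enlarge $F$ so that the image $\Gamma$ of Galois acts trivially modulo $\ell$ on a stable lattice in $V$.
The eigenvalues of elements of $\Gamma$ lie in the torsion-free group $1+\ell\overline{\ZZ}_\ell$, so the Zariski closure of $\Gamma$ is connected.

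The trace is not identically $b$ on $\Gamma$.
Otherwise the semisimplification of $V$ would be trivial, whereas $V$ has a nonzero Hodge--Tate weight.
By connectedness, the analytic subset $\{g\in\Gamma:\tr g=b\}$ has empty interior, and hence Haar measure zero.
By Chebotarev's theorem \cite[I.2.2]{Serre}, the primes whose Frobenius has trace $b$ on $V$ have density zero.

The primes $v\nmid\ell$ of good reduction whose residue field is a prime field $\mathbb F_p$ have density one.
For such $v$, let $a_v\in\ZZ$ be the trace of geometric Frobenius on $\HH^2$; it can also be computed in crystalline cohomology \cite{KM}.
If $D^2_v$ is not ordinary, then all its slopes are positive by Lemma~\ref{lem:degree-two}, and so $p\mid a_v$.
The trace $a_v/p$ on $V$ is then an integer, congruent to $b$ modulo $\ell$, and of absolute value at most $b$ by the Weil conjectures.
Since $\ell>2b$, it equals $b$.
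\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
After enlarging $F$, there is a finite \'etale cover $Y_1\times\dots\times Y_r\to Y$ over $F$ with factors as in the statement.
Put $Z_i=Y_i\times Y_i$ if $Y_i$ is an elliptic curve, and $Z_i=Y_i$ otherwise.
Each $Z_i$ has a symplectic form and $h^{0,2}(Z_i)=1$.
By Proposition~\ref{prop:density} and Theorem~\ref{thm:C}(i), after a further extension there is a set of primes $v$ of density one at which all the $D^j_v(Z_i)$ are ordinary.
The K\"unneth formula gives the same for $Z=\prod_iZ_i$.

The \'etale cohomology of $Y$ is a direct summand of that of $Z$ as a Galois representation.
At a prime of good reduction for both, $D^j_v(Y)$ is therefore a direct summand of the filtered isocrystal $D^j_v(Z)$.
Lemma~\ref{lem:convex}, applied to the two summands, shows that $D^j_v(Y)$ is ordinary when $D^j_v(Z)$ is.

Finally, for all but finitely many $v$ the reduction of $Y$ has torsion-free crystalline cohomology and the same Hodge numbers as $Y$.
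For such a variety, equality of the Newton and Hodge polygons in all degrees is equivalent to Bloch--Kato ordinarity \cite[Proposition~7.3]{BK}.
\end{proof}

\section{Hilbert schemes of Enriques surfaces and their covers}
\label{sec:enriques}

We now construct the varieties of Theorem~\ref{thm:A}, check that they are irreducible symplectic, and compute the relevant slopes.

\subsection{The construction}

Beauville's symplectic form on a Hilbert scheme exists in every characteristic.
We include a proof, since the case $p=2$ is the one we need.

\begin{lemma}\label{lem:hilb}
Let $S$ be a smooth projective surface over $k$ with a nowhere-vanishing $2$-form $\theta$.
Then $S^{[n]}$ admits a symplectic form.
\end{lemma}

\begin{proof}
The scheme $S^{[n]}$ is smooth, projective and irreducible \cite{Fogarty}.
On the locus of reduced subschemes, $\sum_i\mathrm{pr}_i^*\theta$ descends to a closed $2$-form $\sigma$.
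The subschemes supported at no more than $n-2$ points form a subset of codimension at least two \cite{Iarrobino}, and all other subschemes are curvilinear.
It is enough to show that $\sigma$ is regular and nondegenerate at each curvilinear $\xi$, for then $\sigma$ extends to $S^{[n]}$ and its Pfaffian has no zeros.

Choose \'etale coordinates $(x,y)$ near the support of $\xi$ such that $x$ embeds $\xi$ in $\mathbb A^1$, and write $\theta=f\,dx\wedge dy$.
Near $\xi$ the universal subscheme is $\operatorname{Spec}\Oh[t]/(P)$, with $x=t$ and $y=Q(t)$, where
\[
  P=t^n+\sum_{a<n}P_at^a,\qquad Q=\sum_{b<n}Q_bt^b .
\]
The $P_a$ and $Q_b$ are \'etale coordinates on $S^{[n]}$.
At simple roots $x_i$ of $P$, with $y_i=Q(x_i)$, we have $P'(x_i)\,dx_i=-\sum_ax_i^a\,dP_a$ and $dy_i=Q'(x_i)\,dx_i+\sum_bx_i^b\,dQ_b$.
Let $r\colon\Oh[t]/(P)\to\Oh$ take the coefficient of $t^{n-1}$, so that $r(u)=\sum_iu(x_i)/P'(x_i)$ by Lagrange interpolation.
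Then
\[
  \sigma=-\sum_{a,b}r(ft^{a+b})\,dP_a\wedge dQ_b .
\]
This form is regular.
It is nondegenerate because $(u,u')\mapsto r(uu')$ is a perfect pairing and $f$ is a unit in $\Oh[t]/(P)$.
\end{proof}

From now on $p=2$ and $n\ge2$.
Let $S$ be an Enriques surface on which Frobenius acts bijectively on $\HH^1(S,\Oh_S)\simeq k$.
Bombieri and Mumford call these smooth surfaces \emph{singular} Enriques surfaces.
By \cite{BM} they exist over $k$, they satisfy $\omega_S\simeq\Oh_S$ and $\rho(S)=b_2(S)=10$, and they are of the form $S=T/\iota$ for a $K3$ surface $T$ with a fixed-point-free involution $\iota$.

The group $\widetilde G=(\ZZ/2)^n\rtimes\mathfrak S_n$ acts on $T^n$, with quotient the symmetric product $S^{(n)}$.
Let $G\subset\widetilde G$ be the subgroup of index two consisting of the elements which involve $\iota$ an even number of times.
It is the Weyl group of type $D_n$, and is generated by the reflections
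\begin{equation}\label{eq:reflections}
  (z_i,z_j)\longmapsto(z_j,z_i),\qquad (z_i,z_j)\longmapsto(\iota z_j,\iota z_i)\qquad(i<j).
\end{equation}
If an element of $\widetilde G$ fixes a point of $T^n$, then it involves $\iota$ an even number of times along each cycle of its underlying permutation, because $\iota$ has no fixed points.
Such an element lies in $G$.
So $\widetilde G/G$ acts freely on $T^n/G$, and $T^n/G\to S^{(n)}$ is an \'etale double cover.
Using the Hilbert--Chow morphism, define
\[
  X=S^{[n]}\times_{S^{(n)}}(T^n/G).
\]

Let $U\subset T^n$ be the open set of tuples whose images in $S$ are pairwise distinct.
Its complement has codimension two, $G$ acts freely on it, and $X^\circ=U/G$ is a dense open subset of $X$.
Thus $X$ is a smooth projective variety of dimension $2n$, and an \'etale double cover of $S^{[n]}$.

\begin{proposition}\label{prop:irreducible}
The variety $X$ is irreducible symplectic.
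\end{proposition}

\begin{proof}
The form of Lemma~\ref{lem:hilb} pulls back to a symplectic form on $X$.
Pullback to $U$ embeds $\HH^0(X,\Omega^2_X)$ in
\[
  \HH^0(U,\Omega^2)^G=\HH^0(T^n,\Omega^2)^G .
\]
A $K3$ surface has no nonzero global $1$-forms, so $\HH^0(T^n,\Omega^2)$ is the permutation representation $k^n$ of $\mathfrak S_n$.
Its invariants form a line, and hence $h^0(X,\Omega^2_X)=1$.

It remains to show that $X$ is simply connected.
Let $U'\subset T^n$ be the open set where at most one pair of images in $S$ coincide, and let $\widetilde U$ be the blow-up of $U'$ along the smooth subscheme $U'\setminus U$.
The blow-up of the diagonal of $S\times S$ maps to $S^{[2]}$, so $U\to X$ extends to a $G$-invariant morphism $g\colon\widetilde U\to X$.
By purity $U$ is simply connected, and therefore so is $\widetilde U$.

Let $X'\to X$ be a connected \'etale Galois cover with group $A$, and lift $g$ to $g'\colon\widetilde U\to X'$.
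The lift is equivariant for a homomorphism $G\to A$.
This homomorphism is surjective, since it is the map $G=\pi_1^{\et}(X^\circ)\to\pi_1^{\et}(X)\to A$.
Each reflection in \eqref{eq:reflections} fixes a point of $U'\setminus U$, and hence also a point of the exceptional $\mathbb P^1$ above it.
Its image in $A$ has a fixed point on $X'$ and is therefore trivial.
As the reflections generate $G$, we get $A=1$.
\end{proof}

\subsection{Divisors and slopes}

\begin{proposition}\label{prop:picard}
We have $\rho(X)=b_2(X)$. In particular $D^2(X)$ is supersingular.
\end{proposition}

\begin{proof}
We use \'etale cohomology with coefficients in $\QQ_\ell(1)$, where $\ell\ne2$.
By purity, the K\"unneth formula and the vanishing of $\HH^1(T)$,
\[
  \HH^2(X^\circ)=\HH^2(U)^G=\bigl(\HH^2(T)^{\oplus n}\bigr)^G .
\]
A $G$-invariant tuple has equal entries, and its entry is $\iota$-invariant because $(\iota,\iota,1,\dots,1)\in G$.
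Now $\HH^2(T)^\iota=\HH^2(S)$ is spanned by classes of divisors $C$ on $S$, and the $G$-invariant divisor $\sum_i\mathrm{pr}_i^*C$ on $U$ descends to $X^\circ$.
So $\HH^2(X^\circ)$ is spanned by restrictions of divisor classes on $X$.
The kernel of $\HH^2(X)\to\HH^2(X^\circ)$ is spanned by the classes of the divisorial components of $X\setminus X^\circ$.
\end{proof}

\begin{proposition}\label{prop:unit-root}
Let $u_j$ be the dimension of the slope-zero part of $D^j(X)$.
Then $u_0=u_{2n}=1$, and $u_j=0$ for all other $j$.
\end{proposition}

\begin{proof}
For a smooth projective variety $Z$, the slopes of $D^j(Z)$ lie in $[0,j]$, and the slopes $0$ and $j$ have the same multiplicity (Lemma~\ref{lem:HL}).
The slope spectral sequence \cite[II, Corollaire~3.5]{Illusie} gives
\[
  D^j(Z)_j=\HH^0(Z,W\Omega^j_Z)[1/p].
\]
On a smooth variety each $W_r\Omega^j$ is a successive extension of vector bundles \cite[I, Corollaire~3.9]{Illusie}.
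Its sections are therefore determined on any dense open set and extend across subsets of codimension two.
Pulling back to $U$ and extending to $T^n$, we obtain an injection
\[
  D^j(X)_j\lhook\joinrel\longrightarrow\bigl(D^j(T^n)_j\bigr)^G .
\]

Put $E=D^2(T)_2$, so that $\dim E\le h^{2,0}(T)=1$.
Since $D^2(T)^\iota=D^2(S)$ has slope one, $\iota$ acts on $E$ by $-1$.
By the K\"unneth formula,
\[
  \bigoplus_jD^j(T^n)_j=\bigoplus_{I\subseteq\{1,\dots,n\}}E^{\otimes I},
\]
with $E^{\otimes I}$ in degree $2|I|$.
If $i\in I$ and $i'\notin I$, the element of $G$ which applies $\iota$ in the positions $i$ and $i'$ preserves every summand and acts on $E^{\otimes I}$ by $-1$.
So only the empty set and the full set can contribute to the invariants.
This shows that $u_j=0$ for $j\ne0,2n$, and that $u_{2n}\le1$.

For the lower bound we use an Euler characteristic.
We have $u_j=\dim\HH^j_{\et}(X,\QQ_p)$ by \cite[II, \S5]{Illusie}.
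Crew's formula \cite[\S1]{Crew} states that the Euler characteristic $\chi_p$ of $p$-adic \'etale cohomology is multiplied by the degree in an \'etale Galois cover of $p$-power degree.
Hence
\[
  1+u_{2n}=\chi_p(X)=2\,\chi_p(S^{[n]})
\]
is even, and $u_{2n}=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The first assertion follows from Propositions~\ref{prop:irreducible}, \ref{prop:picard} and~\ref{prop:unit-root}.
Thus $X$ is $2^{\mathrm{nd}}$-Artin supersingular but not fully Artin supersingular, which contradicts parts (a) and (d) of Conjecture~\ref{conj:FL}.
A smooth proper uniruled variety $Z$ of dimension $d>0$ has $\HH^d(Z,W\Oh_Z)[1/p]=0$ by \cite{PZ}, that is, $D^d(Z)$ has no slopes below one.
So $X$ is not uniruled, which contradicts parts (b) and (c).
\end{proof}

\begin{remark}
By Theorem~\ref{thm:B}, the variety $X$ is not Mazur--Ogus, and it is not a good reduction of any projective variety with a symplectic form.
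The assumption $n\ge2$ is used in Proposition~\ref{prop:picard}.
For $n=1$ the construction returns the $K3$ surface $T$, and the class of slope zero lies in degree two.
\end{remark}

\end{document}
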